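\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\cE}{\mathcal E}
\newcommand{\MI}{\mathsf I}
\newcommand{\Ent}{\mathsf H}
\newcommand{\KL}{\mathsf D}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Szemer\'edi's theorem from Fourier decay: sharp thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the support of a probability measure on $[0,1]$ with $|\wh\mu(n)|\le c_k|n|^{-1/2}$ contains a $k$-term arithmetic progression, and likewise for every finite pattern. No higher-order uniformity is assumed, and the support may be Lebesgue null. For $k\ge4$ the rate cannot be relaxed by any factor tending to infinity. We also locate the thresholds when the constant is arbitrary. For $k\ge5$ the threshold is $n^{-1/2}(\log n)^{-1/2+o(1)}$. For $k=3$ it is $n^{-1/2}\exp((\log n)^{\theta_*+o(1)})$, where $\theta_*$ is the optimal exponent in Roth's theorem.
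\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\mu$ is a Borel probability measure on $[0,1]$, $e(x)=e^{2\pi ix}$, and $\wh\mu(n)=\int e(-nx)\,d\mu(x)$. A $k$-AP is a $k$-term arithmetic progression in $\R$ with nonzero difference. If $\wh\mu\in\ell^2$, then $\supp\mu$ has positive measure, so it contains a copy of every finite set. We ask how much Fourier decay is really needed.

\subsection*{Previous results}
Full Hausdorff dimension does not force a $3$-AP (Keleti \cite{Ke}). {\L}aba and Pramanik \cite{LP} found $3$-APs under Fourier decay together with a Frostman condition whose exponent is close to $1$ in terms of the constants involved. Their hypotheses were weakened in \cite{HLP,KO,CS}, always with such a dependence on constants. Shmerkin \cite{Sh} showed that the dependence is necessary: there is a measure with $\wh\mu(n)=O_\delta(|n|^{-1/2+\delta})$ for every $\delta>0$ whose support has no $3$-AP. Liang and Pramanik \cite{LiP} extended this to other equations.

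Longer progressions have been obtained from hypotheses of a different kind, such as higher-order Fourier decay \cite{Ca} or thickness \cite{Ya}. This agrees with the discrete setting, where Fourier coefficients do not control the number of $4$-APs \cite{Go}. To my knowledge, no bound on $|\wh\mu|$ that allows singular measures was known to force a $4$-AP.

\subsection*{New results}
Ordinary Fourier decay does force every finite pattern, and the rate at which this happens can be determined exactly.

\begin{main}\label{A}
\textup{(i)} For every finite $F\subset\R$ there is $c(F)>0$ such that if
\[
|\wh\mu(n)|\le c(F)\,|n|^{-1/2}\qquad\text{for all }n\neq0,
\]
then $\supp\mu\supset x+tF$ for some $x\in\R$ and $t>0$.

\textup{(ii)} If $\psi:\mathbb N\to(0,\infty)$ tends to infinity, there is $\mu$ with $|\wh\mu(n)|\le\psi(|n|)|n|^{-1/2}$ for all $n\ne0$ whose support has no $4$-AP.
\end{main}

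Next we allow arbitrary constants, as in \cite{Sh}. The $O$-estimates below are for $n\to+\infty$.

\begin{main}\label{B}
\textup{(i)} If $\wh\mu(n)=O\big((n\log n\log\log n)^{-1/2}\big)$, then $\supp\mu$ contains arbitrarily long arithmetic progressions.

\textup{(ii)} For every $\beta<1/2$ there is $\mu$ with $\wh\mu(n)=O\big(n^{-1/2}(\log n)^{-\beta}\big)$ whose support has no $5$-AP.
\end{main}

By the theorem of Iva\v sev-Musatov \cite{IM,Ko}, there are measures with Lebesgue-null support satisfying the hypothesis of Theorem \ref{B}(i). Their images under $x\mapsto qx \bmod 1$, with $q$ large, satisfy that of Theorem \ref{A}(i). Theorem \ref{B}(ii) shows that the constant in Theorem \ref{A}(i) cannot be arbitrary.

Let $r_k(N)$ be the largest size of a subset of $\{1,\dots,N\}$ without $k$-APs, and put
\[
\theta_*=\limsup_{N\to\infty}\frac{\log\log(N/r_3(N))}{\log\log N}.
\]
Behrend \cite{Be} showed $\theta_*\le1/2$, Kelley and Meka \cite{KM} showed $\theta_*>0$, and Raghavan \cite{Ra} showed $\theta_*\ge1/6$.

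\begin{main}\label{C}
Consider the condition $\wh\mu(n)=O\big(n^{-1/2}\exp((\log n)^\theta)\big)$. If $\theta<\theta_*$, it forces a $3$-AP in $\supp\mu$. If $\theta>\theta_*$, it does not.
\end{main}

In particular, Shmerkin's theorem fails at the endpoint $\delta=0$. One case is left open: for $4$-APs and arbitrary constants, we only place the threshold between the rates in Theorems \ref{A}(ii) and \ref{B}(i).

Theorem \ref{A}(i) follows from a criterion that does not mention Fourier analysis. A \emph{cell of level $j$} is a half-open dyadic interval of length $2^{-j}$. For $\mu$ without atoms, let $f_j$ equal $2^j\mu(I)$ on each such cell $I$. Put $\phi(y)=y\log y-y+1$ and define the \emph{entropy deficit} at scale $j$ by
\[
\eps_j=\int f_{j+1}\log f_{j+1}-\int f_j\log f_j=\int f_j\,\phi(f_{j+1}/f_j).
\]

\begin{main}\label{D}
For every finite $F\subset\R$ there is $\eps_*>0$ with the following property. If $\mu$ has no atoms, $\sup_j\eps_j\le\eps_*$, and
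\begin{equation}\label{hyp}
\sum_{j\in S}\eps_j\le2+\log|S|\qquad\text{for every finite nonempty set }S\text{ of scales},
\end{equation}
then $\supp\mu\supset x+tF$ for some $x\in\R$ and $t>0$.
\end{main}

We prove this without counting patterns. Instead we build, scale by scale, a random copy of $F$ each of whose points has law close to $\mu$. Any two points of a copy can be moved independently. So the construction can continue as long as no two points need a large correction at the same scale.

The difficulty is that correcting one point correlates the others, and this might make such coincidences likely. We rule this out by an information bound. A scale of deficit about $2^{-n}$ at which a given point needs correction takes about $n$ bits to guess, whereas any other point learns only $O(\log^4n)$ bits about it.

We write $\|\cdot\|$ for the total variation norm and $\av g_P$ for the Lebesgue average of $g$ over $P$. Entropy, mutual information and relative entropy are $\Ent$, $\MI$ and $\KL$.

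\section{Theorem \ref{D} implies Theorem \ref{A}(i)}\label{s:red}

Suppose $|\wh\mu(n)|\le c|n|^{-1/2}$. Then $\mu$ has no atoms. An $L^2$-normalized Haar function $h$ of level $j$ satisfies $|\wh h(n)|\le C2^{-j/2}\min(|n|2^{-j},2^j/|n|)$. So the sum of $|\wh\mu(n)\wh h(n)|$ over any residue class modulo $2^j$ is at most $Cc2^{-j}$. Parseval's identity on $\Z/2^j\Z$ gives
\begin{equation}\label{haar}
\|f_{j+1}-f_j\|_2\le Cc .
\end{equation}
Since $\phi(y)\le(y-1)^2$ and $|f_{j+1}-f_j|\le f_j$, we get $\eps_j\le Cc$.

Now let $K=|S|$. By \eqref{haar}, the regions $\{f_j>K\}$ contribute at most $C^2c^2$ to $\sum_{j\in S}\eps_j$. Let $\tilde\phi$ equal $\phi$ on $[0,2K]$ and continue along its tangent line. It is convex, and $\tilde\phi(y)\le1+y\log2K$. Every cell of level $j$ contributes nonnegatively to $\int\tilde\phi(f_{j+1})-\int\tilde\phi(f_j)$, and a cell with $f_j\le K$ contributes exactly its share of $\eps_j$. By telescoping, the regions $\{f_j\le K\}$ contribute at most $1+\log2K$. Thus \eqref{hyp} holds when $c$ is small.

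\section{Proof of Theorem \ref{D}}

We may assume $F=\{\alpha_1,\dots,\alpha_k\}\subset[0,1]$ with $k\ge3$. Write $x_i=x+\alpha_it$. Any two of these forms are coordinates on the $(x,t)$-plane. Constants $C$ depend only on $F$. We choose, in this order, a large integer $w$, a large power of two $n_1$, and a small $\eps_*$. Put $\eta=2^{-w}$ and $\Omega=[0,1)\times[\eta,2\eta)$.

By compactness, it suffices to find for each $N$ a point of $\Omega$ with $f_N(x_i)>0$ for all $i$. So we replace $\mu$ by $f_N\,dx$. Then $\eps_j=0$ for $j\ge N$.

\subsection{Inserting uniform digits}

\begin{lemma}\label{windows}
There are a measure $\tilde\mu$ with $\|\mu-\tilde\mu\|\le\eta$ and deficits $\tilde\eps_j$, and integers $u_b,W_b\ge w$ for $0\le b\le L$, such that:
\begin{enumerate}
\item[(a)] $u_0=W_0=w$, $\ u_b+4W_b\le u_{b+1}$, $\ u_L\ge N$, and $\sum_b2^{-W_b}\le3\eta$;
\item[(b)] $\tilde\eps_j=0$ if $j<u_0$, if $j\ge u_L$, or if $u_b\le j<u_b+4W_b$ for some $b$;
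\item[(c)] the numbers $d_b=\sum_{u_b\le j<u_{b+1}}\tilde\eps_j$ satisfy $d_b\le2^{-n_1}$, and $\sum_{b:\,d_b>2^{-2n}}d_b\le Cn^2$ for all $n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_m=\{j:4^{-m-1}<\eps_j\le4^{-m}\}$. It is empty for $m<m_0$, where $m_0\to\infty$ as $\eps_*\to0$. By \eqref{hyp}, $|S_m|\le Cm4^m$ and $\sum_{S_m}\eps_j\le Cm$.

List $S_m$ in increasing order and mark every $2^m$-th element, with a uniformly random offset. To each marked $j$ attach the interval $[j,j+8m)$. There are at most $Cm2^m$ of these $m$-intervals, and they cover a given scale with probability at most $8m2^{-m}$. Treating $\bigcup_{l\le m}S_l$ and its complement separately, we see that the expected deficit they cover is at most $Cm^32^{-m}$. Fix offsets attaining these bounds.

Let $\mathcal W$ be the union of all these intervals, of $[0,5w)$, and of a half-line starting beyond them and beyond $N$. Then $\sum_{\mathcal W}\eps_j=o(1)$ as $\eps_*\to0$. Let $u_1,\dots,u_L$ be the left ends of the components of $\mathcal W$ other than the first. For $0<b<L$ let $W_b=2m$, where the component contains an $m$-interval, and let $W_L=w$. This gives (a).

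Let $d_b'$ be the $\mu$-deficit of $[u_b,u_{b+1})\setminus\mathcal W$. This interval contains no marked scale, so $S_m$ contributes at most $2^{-m}$ to $d_b'$. Hence $d'_b\le2^{1-m_0}$. Moreover, if $d'_b>2^{-2n-1}$, then at least half of $d_b'$ comes from $m\le2n+2$. The sum of all such $d_b'$ is therefore at most $Cn^2$.

Define $\mu'$ by generating binary digits successively. Digit $j+1$ is fair if $j\in\mathcal W$ or the current cell is $\mu$-null, and otherwise follows the conditional law of $\mu$. Then $\KL(\mu\|\mu')=\sum_{\mathcal W}\eps_j$, so $\|\mu-\mu'\|=o(1)$ by Pinsker's inequality. Define $\tilde\mu$ in the same way, except that all digits are fair once we reach a cell with $\mu'(I)>2\mu(I)$. Such a cell is reached with probability at most $2\|\mu-\mu'\|$, so $\|\mu-\tilde\mu\|=o(1)$. Finally $\tilde\eps_j\le2\eps_j$ for all $j$, and $\tilde\eps_j=0$ on $\mathcal W$. This gives (b) and (c).
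\end{proof}

From now on $\mu$ and $f_j$ refer to $\tilde\mu$. Put $j_b=u_b+2W_b$. It suffices to construct a probability measure $\nu$ on $\Omega$ such that
\begin{equation}\label{goal}
\text{on cells of level $j_L$, the $\nu$-law of each $x_i$ is within $C\eta$ of $\mu$.}
\end{equation}
Indeed, a union bound over $i$ then gives the required point when $\eta$ is small.

\subsection{The random pattern}

For $b<L$ let $p_b=f_{u_{b+1}}/f_{u_b}$, with $p_b=1$ wherever $f_{u_b}=0$, including outside $[0,1)$. The function $p_b$ is constant on cells of level $u_{b+1}$ and has mean $1$ on cells of level $u_b+4W_b$. It is the transition density of $\mu$ from level $j_b$ to level $j_{b+1}$. Put
\[
\chi_b=p_b-1,\qquad \sigma_b=1+\sum_{i}\chi_b(x_i),\qquad \kappa_b=\max(\sigma_b,0).
\]
Since $\chi_b$ has a primitive bounded by $2^{-u_b-4W_b}$,
\begin{equation}\label{cancel}
|\av{\chi_b}_V|\le C2^{-W_b}\quad\text{for every interval $V$ of length at least }C^{-1}2^{-u_b-3W_b}.
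\end{equation}
Let $\bar\kappa_b$ be the average of $\kappa_b$ over dyadic squares of level $u_b+3W_b$. By \eqref{cancel}, $\bar\kappa_b\ge1/2$.

Let $\nu_0$ be uniform on $\Omega$. Given $\nu_b$, with density constant on squares of level $u_b+W_b$, put $\nu_b'=(\kappa_b/\bar\kappa_b)\nu_b$. Let $\nu_{b+1}$ be $\nu'_b$ averaged over squares of level $u_{b+1}+W_{b+1}$. Finally let $\nu=\nu_L$. Then $\nu$ and $\nu_b$ give the same mass to each square of level $u_b+3W_b$.

\subsection{One step, seen from two points}

Fix an ordered pair of distinct indices $(a,c)$. Let $I_b$ and $J_b$ be the cells of level $j_b$ containing $x_a$ and $x_c$. They determine a parallelogram $R_b$, which we call a \emph{tile} and identify with $I_b\times J_b$. A tile $R$ at step $b$ is \emph{regular} if it lies in one square of level $u_b+W_b$ and each image $x_i(R)$ lies in one cell of level $u_b$. Define
\begin{gather*}
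\delta_i(R)=2^{j_b}\int_{x_i(R)}\phi(p_b),\qquad \Delta(R)=\sum_{i\ne a}\delta_i(R),\\
\cE(R)=\sum_{i\ne l}\min(1,\delta_i(R))\min\big(1,\delta_l(R)^{1/2}\big).
\end{gather*}

We drop the subscript $b$ when it is fixed. Since $(\sqrt y-1)^2\le\phi(y)$, Cauchy--Schwarz gives $2^{j_b}\int_{x_l(R)}|\chi|\le C\min(1,\delta_l(R)^{1/2})$. Using the coordinates $(x_i,x_l)$ in each term, we obtain
\begin{equation}\label{neg}
\sum_{i\ne l}\av{\1_{\{p(x_i)\le1-1/k\}}\,|\chi(x_l)|}_R\le C\cE(R),\qquad\text{and hence}\qquad\av{\kappa-\sigma}_R\le C\cE(R).
\end{equation}
For the second bound, note that $\sigma<0$ implies $p(x_i)\le1-1/k$ for some $i$, and that $\sigma\ge-\sum_{l\ne i}|\chi(x_l)|$.

\begin{lemma}\label{kernel}
For each tile $R=I\times J$ at step $b<L$ there is a law $\Pi_R$ for $(I_{b+1},J_{b+1})$ such that:
\begin{enumerate}
\item[(a)] its marginals have density exactly $p_b$ relative to the uniform laws on $I$ and $J$;
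\item[(b)] all conditional laws of $J_{b+1}$ given $I_{b+1}$ have relative entropy at most $C\Delta(R)$ with respect to one fixed law;
\item[(c)] it is within $C(\cE(R)+2^{-W_b})$ of the signed measure induced on tiles by the density $\sigma_b\1_R/|R|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the coordinates $y=x_a\in I$ and $z=x_c\in J$. If $p(y)<1/2$, let $K_y=1$. Otherwise let $g_y=\kappa(y,\cdot)/p(y)$ and $K_y=g_y/\av{g_y}_J$. In this case $\av{g_y}_J\ge1/2$ by \eqref{cancel}, and $|g_y-1|\le2\sum_{i\ne a}|\chi(x_i)|$. For $s\ge-1$, the quantity $\phi(1+s)$ is comparable to $|s|\log(1+|s|)$, an increasing doubling function of $|s|$. Hence
\[
\av{K_y\log K_y}_J=\frac{\av{\phi(g_y)}_J-\phi(\av{g_y}_J)}{\av{g_y}_J}\le C\Delta(R).
\]

Next we compare $p(y)K_y(z)$ with $\sigma$. If $p(y)\ge1/2$, then
\[
\av{|p(y)K_y-\kappa|}_J=|p(y)-\av\kappa_J|\le C2^{-W_b}+\av{\kappa-\sigma}_J.
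\]
If $p(y)<1/2$, then $|p(y)K_y-\sigma|\le\sum_{i\ne a}|\chi(x_i)|$. By \eqref{neg},
\[
\av{|p(y)K_y(z)-\sigma|}_R\le C(\cE(R)+2^{-W_b}).
\]

Sample $y$ with density $p$, and then $z$ with density $K_y$. By \eqref{cancel}, the $z$-marginal of $\sigma$ is $p(z)+O(2^{-W_b})$. So the density of $z$ is within $C(\cE(R)+2^{-W_b})$ of $p$. Using a maximal coupling, apply to $z$ a Markov kernel, not depending on $y$, that makes its density exactly $p$ and changes it with at most that probability. Finally record the cells of level $j_{b+1}$ containing $y$ and $z$. Properties (a) and (c) are clear, and (b) follows from convexity and data processing.
\end{proof}

\begin{lemma}\label{step}
The irregular tiles at step $b$ have total $\nu$-mass at most $C2^{-W_b}$. For any family $\mathcal A$ of regular tiles at step $b<L$,
\[
\sum_{R\in\mathcal A}\nu(R)\,\big\|\nu(R_{b+1}\in\cdot\mid R)-\Pi_R\big\|\le C(2^{-W_b}+2^{-W_{b+1}})+C\sum_{R\in\mathcal A}\nu(R)\cE(R).
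\]
\end{lemma}

\begin{proof}
Inside a square of level $u_b+W_b$, the irregular tiles occupy a proportion $O(2^{-W_b})$. So do the squares of level $u_b+3W_b$ that meet the boundary of a tile. Therefore
\begin{equation}\label{tiles}
\sum_R|\nu(R)-\nu_b(R)|\le C2^{-W_b},
\end{equation}
and the first assertion follows.

The density of $\nu_b'$ is constant on every square of level $u_{b+1}+W_{b+1}$ that misses all the lines $x_l\in2^{-u_{b+1}}\Z$. The other squares have $\nu'_b$-mass $O(2^{-W_{b+1}})$. To see this, bound $\kappa/\bar\kappa$ by $2+2\sum_ip(x_i)$. For $l\neq i$ use the coordinates $(x_i,x_l)$, and for $l=i$ use that $p$ is constant between consecutive lines. Thus $\|\nu_{b+1}-\nu_b'\|\le C2^{-W_{b+1}}$.

On a square $Q$ of level $u_b+3W_b$,
\[
\av{|\kappa/\bar\kappa-\kappa|}_Q=|1-\bar\kappa|\le\min\big(C,\ C2^{-W_b}+\av{\kappa-\sigma}_Q\big).
\]
Use the first bound for squares meeting $\partial R$ and the second for the other squares in $R$. With \eqref{neg}, this gives $\av{|\kappa/\bar\kappa-\sigma|}_R\le C(\cE(R)+2^{-W_b})$.

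If $R$ is regular, $\nu_b$ has constant density on $R$. By Lemma \ref{kernel}(c), the measure induced by $\nu_b'|_R$ on the next tiles is then within $C\nu_b(R)(\cE(R)+2^{-W_b})$ of $\nu_b(R)\Pi_R$. Sum over $\mathcal A$ and apply \eqref{tiles} at steps $b$ and $b+1$, noting that $\cE\le k^2$.
\end{proof}

\subsection{An auxiliary process with exact marginals}

For $n\in\{n_1,2n_1,4n_1,\dots\}$ let $B_n=\{b:2^{-2n}<d_b\le2^{-n}\}$, and write $n(b)=n$ for $b\in B_n$. Steps with $d_b=0$ have $p_b\equiv1$ and contribute nothing below; for them all the sets $U$ are taken to be empty.

We define a second law $\pi^{ac}$ for the nested sequence $R_0\supset\dots\supset R_L$. The $\nu$-laws of $I_0$ and $J_0$ are within $C\eta$ of the uniform law, which is $\mu$ at level $j_0$. So we can start $\pi^{ac}$ from a law of $R_0$ that has exactly uniform marginals and is within $C\eta$ of the $\nu$-law.

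The process \emph{stops} at the first $b<L$ at which one of the following holds:
\begin{enumerate}
\item[(S1)] $R_b$ is irregular;
\item[(S2)] $\sum_{b'\le b,\ b'\in B_n}\Delta(R_{b'})>kn^4$ for some $n$;
\item[(S3)] $\sum_{b'\le b}\Delta(R_{b'})\1_{\{I_{b'}\subset U^{ac}_{b'}\}}>1$;
\item[(S4)] $\sum_{b'\le b}\cE(R_{b'})>\eta$.
\end{enumerate}
Call this time $T^{ac}$, with $T^{ac}=L$ if there is none. For $b<T^{ac}$, draw $R_{b+1}$ from $\Pi_{R_b}$. For $b\ge T^{ac}$, draw $I_{b+1}$ and $J_{b+1}$ independently, each with density $p_b$.

The sets in (S3) are defined along with the process. Let $A_b$ be the event that the process has not stopped before $b$ and (S2) fails at $b$. Then $U_b^{ac}$ is the union of the cells $I$ with
\[
\E_{\pi^{ac}}\big[\Delta(R_b)\1_{A_b}\mid I_b=I\big]>2^{-n(b)/2}.
\]
This uses only the earlier sets and the law of $R_b$, so it is not circular.

By Lemma \ref{kernel}(a), under $\pi^{ac}$
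\begin{equation}\label{causal}
\text{given $R_b$, the laws of $I_L$ and $J_L$ are $\mu(\cdot\mid I_b)$ and $\mu(\cdot\mid J_b)$.}
\end{equation}
By (S2) and Markov's inequality, $\sum_{b\in B_n}\mu(U_b^{ac})\le kn^42^{n/2}$.

We also need a version of $\delta_i(R)$ that depends on one point only. For $y\in\R$ put
\[
\lambda_b(y)=2^{j_b}\int_{I^*}\phi(p_b),
\]
where $I^*$ is the part of the level-$u_b$ cell of $y$ within distance $C2^{-j_b}$ of the level-$j_b$ cell of $y$. For a suitable $C$, we have $\delta_i(R)\le\lambda_b(x_i)$ at every point of every regular tile $R$, for every pair $(a,c)$. Since $f_{j_b}=f_{u_b}$,
\[
\int\lambda_b\,d\mu\le C\int f_{u_b}\phi(p_b)=Cd_b.
\]
Put $U_b=\{\lambda_b>2^{-n(b)/2}\}\cup\bigcup_{a\ne c}U_b^{ac}$. Then
\begin{equation}\label{list}
\sum_{b\in B_n}\mu(U_b)\le Cn^42^{n/2}.
\end{equation}

Say that $(a,c)$ is \emph{bad at time $b$} if, for some $n$,
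\begin{equation}\label{bad}
\sum_{b'\le b,\ b'\in B_n}\lambda_{b'}(x_a)>n^4\qquad\text{or}\qquad\sum_{b'\le b,\ b'\in B_n}\lambda_{b'}(x_a)\1_{U_{b'}}(x_c)>\frac1n .
\end{equation}
This event is determined by the tile $R_b$ of the pair $(a,c)$.

\subsection{The information bound}

We use the following contraction inequality \cite{CIR}. Suppose $Z\to X\to Y$ is a Markov chain and any two conditional laws of $Y$ given $X$ differ by at most $2\rho$ in norm. Then $\MI(Z;Y)\le\rho\,\MI(Z;X)$.

\begin{lemma}\label{info}
If $n_1$ is large, the $\pi^{ac}$-probability that $(a,c)$ is ever bad is at most $\eta$.
\end{lemma}

\begin{proof}
Fix $n$. By \eqref{causal} and Lemma \ref{windows}(c), the first alternative in \eqref{bad} has probability at most $Cn^{-2}$.

For the second, let $Z$ be a random subset of $B_n$ which, given the process, contains each $b$ independently with probability $1-\exp(-n\lambda_b(x_a))$. Then $b\in Z$ with probability at most $Cnd_b$. Since $d_b>2^{-2n}$ and $\sum_{B_n}d_b\le Cn^2$, subadditivity gives
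\[
\Ent(Z)\le Cn^4 .
\]
Let $\mathcal C$ be the event that $x_c\in U_b$ for some $b\in Z$. Given the second alternative in \eqref{bad}, $\mathcal C$ has probability at least $1-1/e$. If $Z$ and $J_L$ were independent, then by \eqref{list} $\mathcal C$ would have probability at most $Cn^52^{-n/2}$. Data processing for the indicator of $\mathcal C$ therefore gives
\begin{equation}\label{fano}
\mathbb P(\mathcal C)\le C\,\frac{\MI(Z;J_L)+1}{n}.
\end{equation}

By \eqref{causal}, $\MI(I_b;J_{b+1}\mid J_b)=0$. So the chain rule gives
\[
\MI(Z;J_L)\le\Ent(J_0)+\sum_b\MI(Z,I_b;J_{b+1}\mid J_b)\le 3w+\sum_b\MI(Z;J_{b+1}\mid R_b).
\]
Also by \eqref{causal}, $Z\to I_{b+1}\to J_{b+1}$ is a Markov chain given $R_b$, and the conditional law of $(Z,I_{b+1})$ depends only on $I_b$. Put $\iota_b(I)=\MI(Z;I_{b+1}\mid I_b=I)$. Then $\sum_b\E\,\iota_b(I_b)\le\Ent(Z)$.

Consider $\MI(Z;J_{b+1}\mid R_b=R)$, where $R=I\times J$. It vanishes if $b\ge T^{ac}$. Otherwise, by Lemma \ref{kernel}(b), Pinsker's inequality and the contraction inequality, it is at most
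\[
C\min\big(\Delta(R),\ \Delta(R)^{1/2}\iota_b(I)\big).
\]
Put $m=16\log_2n$ and split the steps $b<T^{ac}$ into three classes.
\begin{itemize}
\item Those with $n(b)\le m$ contribute at most $Cm^4$, by (S2).
\item Those with $I_b\subset U_b^{ac}$ contribute at most $C$, by (S3).
\item For the rest, $\E[\Delta(R_b)^{1/2}\1_{A_b}\mid I_b]\le2^{-m/4}=n^{-4}$. They contribute at most $Cn^{-4}\Ent(Z)\le C$.
\end{itemize}
Thus $\MI(Z;J_L)\le C(w+\log^4n)$. Insert this in \eqref{fano} and sum over the powers of two $n\ge n_1$.
\end{proof}

\subsection{Conclusion}

Couple $\nu$ and $\pi^{ac}$ step by step. By Lemma \ref{step}, (S1) and (S4),
\begin{equation}\label{close}
\text{the laws of $(R_b)_{b\le T^{ac}}$ under $\nu$ and under $\pi^{ac}$ differ by at most $C\eta$.}
\end{equation}

Outside a set of $\nu$-measure $C\eta$, all tiles of all pairs are regular. Take a point outside this set, and suppose no pair is bad at time $b$. We claim that no process has stopped by time $b$. Condition (S2) fails by the first part of \eqref{bad}. The sum in (S3) is at most $k\sum_n1/n\le1$, by the second part applied to the pairs $(i,a)$. For (S4), note that
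\[
\cE(R_{b'})\le\sum_{i\neq l}\lambda_{b'}(x_i)\big(2^{-n(b')/4}+\1_{U_{b'}}(x_l)\big).
\]
So the sum in (S4) is at most $k^2\sum_n(n^42^{-n/4}+1/n)$, which is at most $\eta$ for large $n_1$. This proves the claim.

Now suppose $b$ is the first time at which some pair is bad, and $(a,c)$ is such a pair. By the claim, $T^{ac}\ge b$. So the stopped sequence of tiles of $(a,c)$ already shows that this pair is bad. By \eqref{close} and Lemma \ref{info}, this has $\nu$-probability at most $C\eta$.

Hence, with $\nu$-probability at least $1-C\eta$, no pair is ever bad and $T^{ac}=L$ for every pair. Now \eqref{close} and \eqref{causal} give \eqref{goal}. This proves Theorems \ref{D} and \ref{A}(i). \qed

\section{Avoiding long progressions: Theorems \ref{A}(ii) and \ref{B}(ii)}

We multiply densities by periodic functions of a quadratic phase. Such factors have flat spectra, a fact exploited in constructions of Iva\v sev-Musatov type. They obstruct progressions because the third differences of a quadratic vanish.

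\begin{lemma}\label{chirp}
Let $0<\ell\le1$, $N\ge\ell^{-4}$ and $q(x)=N(x-x_0)^2/\ell$. Let $g$ be smooth and supported in $[x_0+\ell,x_0+2\ell]$, with $\|g\|_{C^4}\le N^{1/4}$. Let $h$ be smooth and $1$-periodic with mean $1$. Then $G=g\cdot(h(q)-1)$ satisfies
\[
|\wh G(\xi)|\le C_h\begin{cases}N^{-1},&|\xi|\le N,\\ \big(\ell^{1/2}\|g\|_\infty N^{-1/2}+N^{-1}\big)(N/|\xi|)^2,&|\xi|> N.\end{cases}
\]
\end{lemma}

\begin{proof}
We have $\wh G(\xi)=\sum_{r\ne0}\wh h(r)\int g\,e(rq-\xi x)\,dx$, and $2N\le q'\le4N$ on $\supp g$. Unless $|r|N<|\xi|<8|r|N$, two integrations by parts bound the integral by
\[
C\|g\|_{C^2}\,\ell^{-2}\max(|r|N,|\xi|)^{-2}\le CN\max(N,|\xi|)^{-2}.
\]
In every case, with $\tau=rN/\ell$ and $x_*$ the stationary point, the Fresnel formula shows that the integral has modulus
\[
|2\tau|^{-1/2}\Big|\int\wh g(\zeta)\,e\big(\zeta x_*-\zeta^2/4\tau\big)\,d\zeta\Big|\le|\tau|^{-1/2}\big(\|g\|_\infty+C\|g\|_{C^4}/|\tau|\big).
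\]
Use this for the remaining $r$. They satisfy $|r|>|\xi|/8N$, so the sum of $|\wh h(r)|$ over them is at most $C_h(N/|\xi|)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(ii)]
Let $\rho_0\in C_c^\infty(0,1)$ be unimodal, with $0\le\rho_0\le1$ and $\rho_0=1$ on $[\delta,1-\delta]$. Then $|\wh\rho_0(n)|\le\min(2\delta,1/|n|)$ for $n\neq 0$. For small $\delta$ this is at most $\frac14\psi(|n|)|n|^{-1/2}$, and $\int\rho_0\ge\frac34$.

As in \cite{Ke}, we treat one tuple of intervals at a time. Enumerate the quadruples $(P_0,\dots,P_3)$ of disjoint closed rational intervals in $(0,1)$. For the $v$-th, choose smooth functions $0\le\vartheta_i\le1$ with disjoint supports and $\vartheta_i=1$ near $P_i$. Put
\begin{equation}\label{mult}
\rho_v=\rho_{v-1}\Big(1+\sum_i\vartheta_i\,\big(h(q-s_i)-1\big)\Big).
\end{equation}
Here $q=N(x+1)^2$ and $(s_i)=(\frac12,0,0,0)$. The function $h\ge0$ is smooth, periodic, of mean $1$, and supported within $1/20$ of $\Z$. Every $4$-AP $(y_i)$ satisfies
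\begin{equation}\label{third}
q(y_0)-3q(y_1)+3q(y_2)-q(y_3)=0 .
\end{equation}
Since $8/20<1/2$, no $4$-AP in $\supp\rho_v$ has $y_i\in P_i$ for all $i$.

By Lemma \ref{chirp}, $|\wh\rho_v(n)-\wh\rho_{v-1}(n)|$ is at most $C_v/N$ for $|n|\le N$ and at most $C_v|n|^{-1/2}$ otherwise. Since $\psi\to\infty$, we can take $N$ so large that this is at most $2^{-v-2}\psi(|n|)|n|^{-1/2}$ for all $n\neq0$, and at most $2^{-v-2}$ for $n=0$. The $\rho_v$ then converge weakly to a measure of mass at least $1/2$, supported in $\bigcap_v\supp\rho_v$. Normalizing it gives $\mu$.
\end{proof}

For Theorem \ref{B}(ii) we must remove many progressions at once while increasing the density very little. We assign the phases by a colouring, an idea from the constructions of uniform sets with few progressions in \cite{Ru,DTZ}.

\begin{proof}[Proof of Theorem \ref{B}(ii)]
We may assume $\beta>0$. Let $M\ge10^4$ be a large perfect square.

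\emph{Colours and phases.} Cover $\{1,\dots,100M\}$ by translates of a Behrend set \cite{Be}. This gives a colouring $\gamma$ with colours $1,\dots,r$, where $r=M^{o(1)}$, that has no monochromatic $3$-AP. After refining it, we may assume that equal colours imply congruence modulo $4$.

Put $D=10r^3$, $Q=10D^3$ and $s(\gamma)=\gamma+D\gamma^2+D^2\gamma^3$. Then
\begin{equation}\label{colour}
s(\gamma_0)-3s(\gamma_1)+3s(\gamma_2)-s(\gamma_3)\equiv0\pmod Q\quad\Longrightarrow\quad\gamma_1=\gamma_2 .
\end{equation}
Indeed, by size the congruence is an equality, and it holds for each of the three powers separately. So the measure $\delta_{\gamma_0}-3\delta_{\gamma_1}+3\delta_{\gamma_2}-\delta_{\gamma_3}$ annihilates all cubics and must vanish.

Let $h\ge0$ be smooth, periodic, of mean $1$, and supported within $1/(10Q)$ of $\Z$, with $H=\|h\|_\infty\le20Q$. Since $Q=M^{o(1)}$, we can fix $M$ with $H\le M^{1/4-\beta/2}$.

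\emph{The construction.} Let $\rho_0$ be a smooth probability density supported in a subinterval of $(0,1)$ of length $1/(4M)$. At step $v\ge1$ put $\ell=\ell_v=M^{-\lceil v/2\rceil}$ and $t_v=AM^{v/2}$, where $A$ is a large integer. Cut $\R$ into pieces of length $\ell$, shifting the grid by $\ell/2$ when $v$ is even. At most $t_v$ pieces meet $[0,1]$. Give each of them its own power of two $N\in[2^{t_v},2^{2t_v}]$ and the corresponding quadratic $q$ from Lemma \ref{chirp}.

Take a smooth partition of unity $\vartheta_i(x)=\vartheta(100Mx/\ell-i)$, with $\vartheta\geq 0$ and $\supp\vartheta\subset(-1,1)$. In each piece keep the indices $i$ for which $\supp\vartheta_i$ lies in the interior of the piece, and colour them by a translate of $\gamma$. Define $\rho_v$ on that piece by \eqref{mult}, with $s_i=s(\gamma(i))/Q$.

\emph{Fourier decay.} We have $\|\rho_v\|_\infty\le CH^v$. For large $A$, the Leibniz rule gives $\|\rho_v\|_{C^4}\le2^{9t_v}$. Since $t_{v+1}\ge100t_v$, Lemma \ref{chirp} applies to each of the at most $100M$ functions $g=\rho_{v-1}\vartheta_i$ in a piece. Moreover,
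\[
\ell_v^{1/2}\|g\|_\infty\le CM^{-v/4}H^v\le CM^{-\beta v/2}\le C_A(\log N)^{-\beta}.
\]
The frequencies $N$, over all pieces and all steps, are distinct powers of two. So the total change of mass is $O(2^{-A})$, and the $\rho_v$ converge weakly to a nonzero measure. For $n\ge2$ its Fourier coefficients are at most
\[
\frac Cn+C_A\sum_{N\le n}(\log N)^{-\beta}N^{3/2}n^{-2}=O\big(n^{-1/2}(\log n)^{-\beta}\big).
\]

\emph{No progressions.} Suppose the support contains a $5$-AP $(y_m)_{m=0}^4$. Its diameter lies in $(\ell/(4M),\ell/4]$ for some $\ell=M^{-l}$ with $l\ge1$. At one of the two steps using this $\ell$, the progression lies within $3\ell/8$ of the centre of a piece. There the retained $\vartheta_i$ sum to $1$. So there are indices $i_m$ with $|100My_m/\ell-i_m|<1$ and $q(y_m)$ within $1/(10Q)$ of $s_{i_m}+\Z$. These indices are distinct, since the common difference exceeds $\ell/(16M)$.

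Apply \eqref{third} and \eqref{colour} to the first four points and to the last four. We find that $i_1,i_2,i_3$ have the same colour. The integer $i_1-2i_2+i_3$ is then divisible by $4$ and has modulus less than $4$. So $i_1,i_2,i_3$ is a monochromatic $3$-AP, a contradiction.
\end{proof}

\section{Arbitrary constants: the positive results}

Multiplying $\mu$ by a smooth bump preserves the decay conditions in Theorems \ref{B} and \ref{C}. So we may assume that $\supp\mu$ lies in a subinterval of $(0,1)$ of length less than $1/4$. Progressions modulo $1$ in the support are then real progressions, and we work on $\T=\R/\Z$. Put
\[
\Lambda_\omega(F_1,\dots,F_k)=\iint\omega(t)\prod_{i=1}^kF_i(x+it)\,dx\,dt,
\]
and write $\Lambda_\omega(F)$ when all the $F_i$ equal $F$. We use the weight $\omega=1$ and the weights
\[
\omega_D(t)=1-2\Big|\frac1D\sum_{m=1}^De(mt)\Big|^2 .
\]
Since $\omega_D(0)=-1$, the set $\{\omega_D>0\}$ stays away from $0$. By compactness, it suffices to find a single $D$ such that $\Lambda_{\omega_D}(F)>0$ for functions $F\ge0$ supported in arbitrarily small neighbourhoods of $\supp\mu$.

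We use Varnavides' averaging argument \cite{Va} in the following form:
\begin{equation}\label{varn}
A\subset\T,\quad r_k(M)\le|A|M/2\quad\Longrightarrow\quad\Lambda_1(\1_A)\ge|A|/(2M).
\end{equation}
To prove it, note that $X=\{1\le m\le M:x+mt\in A\}$ contains at least $|X|-r_k(M)$ progressions, and average over $(x,t)$.

\begin{proof}[Proof of Theorem \ref{C} for $\theta<\theta_*$]
We may assume $\theta>0$. Let $\rho_N$ be $\mu$ convolved with a smooth probability bump of width $1/N$. The series $\Lambda=\sum_n\wh\mu(n)^2\wh\mu(-2n)$ converges absolutely, and the decay hypothesis gives
\[
|\Lambda-\Lambda_1(\rho_N)|\le CN^{-1/3},\qquad K:=\|\rho_N\|_2^2\le C\exp\big(3(\log N)^\theta\big).
\]
By Cauchy--Schwarz, $A=\{\rho_N\ge1/2\}$ has measure at least $1/(4K)$.

Fix $\theta'\in(\theta,\theta_*)$. There are arbitrarily large $M$ with $M/r_3(M)\ge\exp((\log M)^{\theta'})$. For such $M$ and $N=M^6$, \eqref{varn} applies and gives $\Lambda\ge1/(64KM)-CM^{-2}>0$.

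Since $\wh\mu\in\ell^3$, the numbers $b_m=\sum_n|\wh\mu(n)\wh\mu(n-m)\wh\mu(m-2n)|$ tend to $0$ as $|m|\to\infty$. Uniformly in $N$,
\[
|\Lambda_1(\rho_N)-\Lambda_{\omega_D}(\rho_N)|\le\frac2D\sum_{|m|<D}b_m.
\]
So for a fixed large $D$, we have $\Lambda_{\omega_D}(\rho_N)>0$ for all large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(i)]
Fix $k\ge5$ and $\gamma=1/(100k)$. We use the bound
\begin{equation}\label{lss}
r_k(M)\le C_kM\exp\big(-(\log\log M)^{c_k}\big),\qquad c_k>0,
\end{equation}
of Leng, Sah and Sawhney \cite{LSS}. The computation behind \eqref{haar} now gives $\|f_{j+1}-f_j\|_2\le C(j\log j)^{-1/2}$. Hence $\|f_j\|_2^2\le C\log\log j$ for large $j$. Let $J$ be large, let $K=\|f_J\|_2^2$, and let $N\ge J$ be arbitrary. Write $E_j$ for averaging over cells of level $j$.

\emph{Truncation.} Stop the martingale $(f_j)_{j\le N}$ when it first exceeds $\max(j,J)^\gamma$. Let $g$ be its final value and $B$ the set where it was stopped. Then $E_jg\le2\max(j,J)^\gamma$, and the increments of $g$ are dominated by those of $(f_j)$. Splitting the stopping time into dyadic ranges gives
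\[
\int_Bg\le\sum_{s\ge0}(2^sJ)^{-\gamma}\|f_{2^{s+1}J}\|_2^2\le J^{-\gamma/2}.
\]
The set $A=\{1/4\le E_Jg\le4K\}$ carries at least half the mass of $g$, so $|A|\ge1/(8K)$. Put $G=\1_Ag$ and $G'=\1_{A\cap B}\,g$. The function $G-G'\ge0$ vanishes wherever $f_N$ does. So it suffices to show that $\Lambda_{\omega_J}(G-G')>0$ for a value of $J$ independent of $N$.

\emph{High frequencies.} Let $S_j$ be the multiplier $m(n/2^j)$, where $m$ is smooth, equals $1$ on $[-1,1]$, and vanishes outside $[-2,2]$. For a large constant $l=l(k)$ put $a_j(F)=\sum_{|i-j|\le l}\|(S_{i+1}-S_i)F\|_2$. We use the standard comparison with the Haar expansion,
\[
a_j(F)\le C\sum_i2^{-|i-j|/2}\|E_{i+1}F-E_iF\|_2 .
\]
Let $J'=J+\lceil\log^2J\rceil$. For $j,R\ge J'$, this comparison and the bound on $E_jg$ give
\begin{gather*}
a_j(G)\le Cj^{-1/2},\qquad\|S_{J'}G-E_JG\|_2\le J^{-0.45},\\
\|S_jG\|_\infty+\|S_jG'\|_\infty\le Cj^\gamma,\qquad\sum_{J'\le j\le R}a_j(G')^2\le CR^{2\gamma}.
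\end{gather*}
The last estimate follows from the preceding one by Plancherel.

Let $\omega\in\{1,\omega_J\}$, and let all the $F_i$ equal $G$, except possibly one which equals $G'$. Expand
\[
\Lambda_\omega(S_{j+1}F_1,\dots,S_{j+1}F_k)-\Lambda_\omega(S_jF_1,\dots,S_jF_k)
\]
into $k$ terms, each having one factor $(S_{j+1}-S_j)F_i$. Split every other factor into its low part $S_{j-l}F$ and a remainder. The frequencies $n_i$ that contribute satisfy $|\sum_i(i-i_0)n_i|\le J$ for every $i_0$. Hence the terms with fewer than two remainders vanish.

In each surviving term, bound the difference factor and two remainders in $L^2$, by Cauchy--Schwarz with one of their arguments fixed. Bound the other factors in $L^\infty$. The result is at most $Cj^{k\gamma-1}\big(j^{-1/2}+a_j(G')\big)$, and the sum of this over $j\ge J'$ is $O(J^{-1/3})$. Replacing $S_{J'}G$ by $E_JG$ costs another $O(J^{-1/3})$. Thus
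\[
\Lambda_{\omega_J}(G)=\Lambda_{\omega_J}(E_JG)+O(J^{-1/3}),\qquad\Lambda_1(G,\dots,G',\dots,G)\le CK^kJ^{-\gamma/2}.
\]

\emph{The main term.} We have $0\le G'\le G$, $\ |\omega_J|\le1$ and $\int|1-\omega_J|=2/J$. Therefore
\[
\Lambda_{\omega_J}(G-G')\ge4^{-k}\Lambda_1(\1_A)-CK^kJ^{-\gamma/2}.
\]
Since $K\le C\log\log J$, the bound \eqref{lss} lets us take $M=\lfloor J^{\gamma/4}\rfloor$ in \eqref{varn}. Then $\Lambda_1(\1_A)\ge J^{-\gamma/4}/(16K)$, so the right-hand side is positive for large $J$.
\end{proof}

\section{Proof of Theorem \ref{C} for $\theta>\theta_*$}

Shmerkin \cite{Sh} uses random translates of progression-free sets. We also dilate them at random, both modulo a prime and in $\R$. This lets the branching numbers grow polynomially in the scale without losing a power in the decay.

Fix $\theta_*<\theta'<\min(\theta,1)$ and a large $Q_0$. Let $M_v$ be a prime in $[Q_v^{1/2},2Q_v^{1/2}]$, and let $Q_{v+1}=100M_vQ_v$. By the definition of $\theta_*$ there is a progression-free set $X_v\subset\Z/M_v\Z$ with
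\[
|X_v|\ge M_v\exp\big(-(\log M_v)^{\theta'}\big).
\]
Put $P_v=\prod_{i<v}|X_i|$ and $R_v=Q_v/P_v$. Since $\log Q_v$ grows geometrically, $R_v\le C\exp(C(\log Q_v)^{\theta'})$.

Start from $[0,1/Q_0]$. Replace each interval $[y,y+1/Q_v]$ of generation $v$ by the intervals of length $1/Q_{v+1}$ with left ends
\[
y+Q_v^{-1}\Big(u+s\Big\{\frac{az+c}{M_v}\Big\}\Big),\qquad z\in X_v.
\]
Here $u\in[0,\frac14]$, $s\in[\frac14,\frac12]$, $a\in(\Z/M_v\Z)^\times$ and $c\in\Z/M_v\Z$ are uniform, and all choices for all intervals are independent. Let $\mu$ give mass $1/P_v$ to each interval of generation $v$.

The left ends of the children of an interval lie on a grid of spacing at least $25/Q_{v+1}$. So a $3$-AP in their union gives a progression in $aX_v+c$, and must lie in a single child. Hence $\supp\mu$ has no $3$-AP.

Let $\mu_v$ be the expectation of $\mu$ given the first $v$ generations. It is the uniform measure on the left ends of generation $v$, convolved with the law $\beta_v$ of the sum of all later offsets. Because of the term $u/Q_v$, we have $|\wh\beta_v(n)|\le C\min(1,Q_v/n)$ for $n\ge1$. Also
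\[
\wh\mu_{v+1}(n)-\wh\mu_v(n)=\wh\beta_{v+1}(n)\,\frac1{P_v}\sum_ye(-ny)\,(Y_y-\E Y_y),
\]
where $Y_y$ is the average of $e(-n\,\cdot)$ over the offsets of the children of $y$. The $Y_y$ are conditionally independent and bounded by $1$.

For $z\ne z'$, the pair $(az+c,az'+c)$ is uniform among pairs of distinct residues. Therefore
\[
\E|Y_y|^2\le\frac1{|X_v|}+2\,\E_s\,\Phi(sn/Q_v),\qquad\Phi(\xi)=\Big|\frac1{M_v}\sum_{m=0}^{M_v-1}e(\xi m/M_v)\Big|^2 .
\]
The function $\Phi\le1$ has period $M_v$ and integral $1$ over a period. So $\E|Y_y|^2\le CV$, where $V=1/|X_v|+\min(1,Q_v/n)$. Note also that $1/P_v\le CV$.

Apply Bernstein's inequality and a union bound over all $v$ and $n$. With positive probability, for all $v\ge0$ and $n\ge1$,
\[
|\wh\mu_{v+1}(n)-\wh\mu_v(n)|\le C\log(Q_vn)\sqrt{\frac V{P_v}}\,\min\Big(1,\frac{Q_{v+1}}n\Big)\le C\log(Q_vn)\sqrt{\frac{R_{v+1}}{\max(Q_v,n)}}\,.
\]
There are $O(\log\log n)$ terms with $Q_v\le n$, and the remaining terms decrease at least geometrically. Summing, and using $\wh\mu_0(n)=O(1/n)$, we obtain
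\[
\wh\mu(n)=O\big(n^{-1/2}\exp(C(\log n)^{\theta'})\big).
\]
Since $\theta'<\theta$, this proves the theorem. \qed

\end{document}
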